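\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\bP}{\mathbf P}
\newcommand{\bU}{\mathbf U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm O}
\newcommand{\UU}{\mathrm U}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\operatorname{Hom}}
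\newcommand{\gr}{\operatorname{gr}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\title[Automatic continuity of theta lifts and periods]
{Automatic Continuity of Theta Lifts and Gan--Gross--Prasad Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Harish-Chandra modules, automatic continuity, oscillator
representation, branching laws, translation functors}
\subjclass[2020]{22E46, 22E47, 11F27}

\begin{document}

\begin{abstract}
We prove automatic continuity for the archimedean Gan--Gross--Prasad
periods of codimension one and for the Fourier--Jacobi periods of equal
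rank. Consequently, the multiplicity one theorems of Sun and Zhu hold for
Harish-Chandra modules. We also show that the algebraic and the smooth
full theta lifts agree for every irreducible reductive dual pair.
\end{abstract}

\maketitle

\section*{Introduction}

A representation of a real reductive group has an algebraic form, its
{\it Harish-Chandra module}, and an analytic form, its space of
{\it smooth vectors}. By the theorem of Casselman and Wallach
\cite{C2,Wa}, the two forms give equivalent categories. They can behave
differently on restriction to a subgroup. For instance, a Whittaker
functional on a Harish-Chandra module need not be continuous
\cite{Kos2}. A result which rules out such behavior is called an
{\it automatic continuity theorem}. Casselman proved one for the
nilradical of a minimal parabolic subgroup, and van den Ban--Delorme
\cite{BaD} and Brylinski--Delorme \cite{BrD} proved one for symmetric
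subgroups.

In \cite{H2}, Howe constructed the {\it theta correspondence} in both an
algebraic and a smooth version. Bao and Sun \cite{BS} showed that the two
versions match the same irreducible representations, provided that the
dual pair has no quaternionic factor of type I. The stronger question is
whether the {\it full} theta lifts, which are often reducible, are the
same in the two versions.

A parallel question arises for branching laws. For a reductive subgroup
$G'\subset G$ and Harish-Chandra modules $\pi$ and $\tau$, there is an
inclusion
\begin{equation}\label{eq:incl}
\Hom_{G'}(\pi^\infty,\tau^\infty)\subset \Hom_{\g',K'}(\pi,\tau).
\end{equation}
Kobayashi \cite{Ko1,Ko2} suggested that it is an equality when
$(G\times G')/\operatorname{diag}G'$ is real spherical. The basic
examples are the pairs of Gan, Gross and Prasad \cite{GGP}, namely the
real forms of $(\GL_{n+1},\GL_n)$ and $(\OO_{n+1},\OO_n)$ and the complex
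pairs themselves. For these pairs and irreducible $\pi,\tau$, the left
side of \eqref{eq:incl} has dimension at most one, by Sun--Zhu \cite{SZ}
(see also \cite{AG}). Their proof uses distributions and gives no bound
on the right side. To our knowledge, equality has been established only
in special situations, such as trilinear forms for $\GL_2$ \cite{Lo} and
spherical principal series in real rank one \cite{FO}.

Our method has a parallel in category $\mathcal O$. In \cite{GJKK}, Grantcharov,
Jung, Kang and Kim replaced the finite-dimensional factor of a
translation functor by the infinite-dimensional induced module $L(e_n)$,
building on Fiebig \cite{Fi} and K\aa hrstr\"om \cite{Ka}. The tensor
product then has infinite length. They compute it on induced modules, and
the center cuts out a piece of finite length. We use a similar procedure
twice. The first time, the infinite-dimensional factor is
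$U(\g)/U(\g)\kk$, and the product is studied over the algebra of
invariant differential operators before any character is fixed. The
second time, it is an oscillator module, which for $\UU(n-1,1)$ has
$L(e_n)$ as a direct summand. No theorem of
\cite{GJKK} is needed.

Our main result is that \eqref{eq:incl} is an equality for all the
Gan--Gross--Prasad pairs above and all Harish-Chandra modules,
irreducible or not. We prove the same for the Fourier--Jacobi spaces
$\Hom(\pi\otimes\omega,\tau)$, where $\omega$ is the oscillator module.
Along the way we show that the two full theta lifts agree for every
irreducible dual pair, including the quaternionic ones. We do not treat
the remaining real spherical pairs in Kobayashi's question.

Section 1 contains the facts on globalizations that we need. In Section 2
we prove \eqref{eq:incl} to be an equality for five families of
quasi-split pairs. Section 3 deals with oscillator modules. In Section 4
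we tensor with them to reach all the other cases, and we state and prove
the main theorem. The last section gives the consequences for
multiplicities, theta lifts and translation functors.

\section{Harish-Chandra modules and their globalizations}

By a real reductive group $G$ we mean a finite cover of the group of real
points of a reductive algebraic group. We fix a maximal compact subgroup
$K$ and an algebraic norm $\|\cdot\|$ on $G$. Maximal compact subgroups of
subgroups are always chosen compatibly. Lie algebras are complexified, and
$Z(\g)$ is the center of $U(\g)$. An ideal is {\it cofinite} if it has
finite codimension.

A {\it Harish-Chandra module} is a $(\g,K)$-module $\pi$ of finite length.
Its contragredient is $\pi^\vee$. A $(\g,K)$-module killed by a cofinite
ideal of $Z(\g)$ has finite length if it is finitely generated or
admissible. An {\it SF-representation} is a smooth Fr\'echet
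representation of moderate growth. An example is the space $\cA_r(G)$ of
smooth functions all of whose right derivatives are $O(\|g\|^r)$.

We use two theorems of Harish-Chandra. A smooth $Z(\g)$-finite function on
$G$ which is $K$-finite on one side is analytic. If it is right $K$-finite
and $O(\|g\|^r)$, then it lies in $\cA_r(G)$.

\begin{theorem}[\cite{C2,Wa,BK}]\label{CW}
Let $\pi$ be a Harish-Chandra module and $S$ an SF-representation.
\begin{enumerate}
\item There is a unique SF-representation $\pi^\infty$ whose module of
$K$-finite vectors is $\pi$. The pairing of $\pi$ with $\pi^\vee$ extends
continuously to $\pi^\infty\times(\pi^\vee)^\infty$.
\item Every $(\g,K)$-map $\pi\to S$ extends to a continuous $G$-map
$\pi^\infty\to S$. If the first map is injective, the second is a closed
embedding.
\item A continuous $G$-map $S\to\pi^\infty$ whose image contains $\pi$ is
surjective.
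\end{enumerate}
\end{theorem}

We give $\pi$ the topology induced from $\pi^\infty$. Tensor products
carry the projective topology.

\begin{definition}
Let $S_0$ be a dense $(\g,K)$-submodule of an SF-representation $S$.
A linear functional on $S_0$ is {\it finite for $G$} if it vanishes on all
but finitely many $K$-isotypic components and on $JS_0$ for some cofinite
ideal $J\subset Z(\g)$. We say that $S_0$ {\it has property} (AC) {\it for
$G$} if every such functional is continuous.
\end{definition}

The property is not affected by passing to a subgroup of finite index or
to a finite cover, or by twisting with a character. A finite functional
$\xi$ generates a Harish-Chandra module $\Xi$ inside the algebraic dual of
$S_0$. Thus $\xi$ is the composite of a $(\g,K)$-map $S_0\to\Xi^\vee$ with
a $K$-finite functional on $\Xi^\vee$.

\begin{lemma}\label{extend}
The module $S_0$ has {\rm (AC)} for $G$ if and only if every $(\g,K)$-map
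$T$ from $S_0$ to a Harish-Chandra module $\tau$ extends to a continuous
$G$-map $S\to\tau^\infty$.
\end{lemma}

\begin{proof}
The condition is sufficient because $K$-finite functionals on $\tau$ are
continuous.

Assume (AC), and let $\xi_1,\dots,\xi_k$ generate $\tau^\vee$. Each
$\xi_j\circ T$ extends to a continuous functional $\eta_j$ on $S$, which
is again $K$-finite and $Z(\g)$-finite. For large $r$, the formulas
$$\alpha(s)(g)=(\eta_j(gs))_j,\qquad \beta(v)(g)=(\xi_j(gv))_j$$
define continuous $G$-maps from $S$ and $\tau^\infty$ to $\cA_r(G)^k$. The
map $\beta$ is injective on $\tau$, so it is a closed embedding. For
$s\in S_0$, the analytic functions $\alpha(s)$ and $\beta(Ts)$ have the
same derivatives at all points of $K$, so they are equal. Hence
$\alpha(S)\subset\beta(\tau^\infty)$, and $\beta^{-1}\alpha$ extends $T$.
\end{proof}

\begin{lemma}\label{descend}
Let $T\colon S\to\pi^\infty$ be a continuous $G$-map with $T(S_0)=\pi$.
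\begin{enumerate}
\item The map $T$ is surjective and open, and $S_0\cap\ker T$ is dense in
$\ker T$.
\item Let $E$ be a locally convex space and $\xi$ a bilinear form on
$\pi\times E$. If $(s,e)\mapsto\xi(Ts,e)$ is continuous on $S_0\times E$,
then $\xi$ is continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first assertion follows from Theorem \ref{CW}(3) and the open
mapping theorem. In each $K$-isotypic component of $S$, the kernel is
closed of finite codimension and $S_0$ is dense. A dense subspace meets a
closed subspace of finite codimension in a dense subspace of the latter.
Since the $K$-finite vectors are dense in $\ker T$, the second assertion
follows.

(2) Choose continuous seminorms with $|\xi(Ts,e)|\le p(s)q(e)$. Then
$|\xi(v,e)|\le \bar p(v)q(e)$, where $\bar p(v)$ is the infimum of $p$ on
$S_0\cap T^{-1}(v)$. By (1), this is also the infimum on $T^{-1}(v)$, and
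$\bar p$ is a continuous seminorm.
\end{proof}

\section{Quasi-split pairs}

In this section $n\ge1$, and $(G,G')$ is one of the pairs
\begin{equation}\label{eq:pairs}
\begin{gathered}
(\GL_{n+1}(\R),\GL_n(\R)),\qquad (\GL_{n+1}(\C),\GL_n(\C)),\\
(\SO_{2n+1}(\C),\SO_{2n}(\C)),\\
(\SO(n+1,n),\SO(n,n)),\qquad (\UU(n+1,n),\UU(n,n)).
\end{gathered}
\end{equation}
All these are real points of connected quasi-split groups. Write
$\g=\kk\oplus\p$ and $\g'=\kk'\oplus\p'$ for the Cartan decompositions. We
identify $\p$ and $\p'$ with their duals by the trace form.

Put $\bG=G\times G'$ and $\bK=K\times K'$, and let $H\cong G'$ be the
diagonal subgroup. Let $\bP=MAN$ be a Borel subgroup of $\bG$. For
$\lambda\in\fa^*$, the spherical principal series $I(\lambda)$ consists of
the smooth functions with $f(mang)=a^{\lambda+\rho}f(g)$. We realize it on
$C^\infty(M\backslash\bK)$ and write $C_0$ for the $\bK$-finite vectors.

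Set $\bU_G=U(\g)/U(\g)\kk$ and $\bU=\bU_G\otimes\bU_{G'}$. The algebra
$D=\bU^{\bK}$ of invariant differential operators acts on $\bU$ by module
endomorphisms. Both $\bU$ and $D$ are filtered by degree.

\begin{theorem}[Harish-Chandra; \cite{KR,Kos1}]\label{sph}\hfill
\begin{enumerate}
\item The action on $1\in I(\lambda)$ identifies $D$ with the Weyl group
invariants in $\C[\fa^*]$. The algebra
$R:=\gr D=\C[\p]^K\otimes\C[\p']^{K'}$ is a polynomial ring in $\dim\fa$
variables.
\item As a module over $\bK$ and $D$, we have $\bU\cong C_0\otimes D$.
\item If $\operatorname{Re}\lambda$ is dominant, then $1$ generates the
Harish-Chandra module of $I(\lambda)$.
\end{enumerate}
\end{theorem}

The next lemma is classical invariant theory. Let $x'$ denote the
projection of $x\in\p$ to $\p'$.

\begin{lemma}\label{inv}
The map $x\mapsto(x,-x')$ induces an isomorphism $R\to\C[\p]^{K'}$.
\end{lemma}

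\begin{proof}
The sign plays no role. We first replace the special orthogonal groups by
full orthogonal groups.

For the first three pairs, write
$x=\left(\begin{smallmatrix}a&u\\ v^t&c\end{smallmatrix}\right)$. This
matrix is symmetric, arbitrary and skew-symmetric, respectively. For the
last two pairs, $x$ is given by matrices
$\left(\begin{smallmatrix}y\\ v^t\end{smallmatrix}\right)$ and $(z\ \ u)$
of sizes $(n+1)\times n$ and $n\times(n+1)$, which are transposes of each
other in the orthogonal case. There we put $a=zy$ and $c=0$.

By the first fundamental theorem for general linear and orthogonal groups
(see \cite{Pr}), $\C[\p]^{K'}$ is generated by $c$, the
$\operatorname{tr}a^k$ and the $v^ta^ku$. The image of $R$ contains the
coefficients of $\det(t-a)$. It also contains those of $\det(t-x)$ in the
first three cases and those of $\det(t-a-uv^t)$ in the last two. Dividing
these polynomials by $\det(t-a)$ gives
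$$t-c-\sum_{k\ge0}(v^ta^ku)\,t^{-k-1}\quad\text{and}\quad
1-\sum_{k\ge0}(v^ta^ku)\,t^{-k-1},$$
respectively. So our map is surjective.

Invariants separate the orbits of $K'$ on the real form of $\p$. Hence
$\C[\p]^{K'}$ has dimension at least $\dim\p-\dim K'$. This number is
$2n+1$ for the first two pairs and $2n$ for the others, so it equals
$\dim\fa$. Thus the map is injective.

Now return to the special orthogonal groups, and let $R_1$ be the ring just
considered. We have $R=R_1\oplus R_1\mathrm{Pf}$, where $\mathrm{Pf}$ is
the Pfaffian on $\p'$. It is nonzero and changes sign under the remaining
elements of the orthogonal group, so $R$ embeds in $\C[\p]^{K'}$. The
latter ring is finite of rank at most two over $R_1$. It is therefore
integral over $R$ with the same field of fractions, and it equals $R$
because $R$ is normal.
\end{proof}

Let $F$ be a finite-dimensional algebraic representation of $\bG$. We
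consider the $D$-module of coinvariants
$$\cM(F):=(F\otimes\bU)_{\h,K'}.$$

\begin{prop}\label{rank}
The $D$-module $\cM(F)$ is finitely generated and torsion-free, of rank at
most $\dim F$.
\end{prop}

\begin{proof}
Since $\bU_{G'}$ is induced, the tensor identity gives
$$(F\otimes\bU_G)\otimes\bU_{G'}\cong
U(\g')\otimes_{U(\kk')}(F\otimes\bU_G).$$
Hence $\cM(F)\cong(F\otimes\bU_G)^{K'}$. In this description $\bU_G^K$
acts by endomorphisms of $\bU_G$, and an element of $U(\g')^{K'}$ acts on
$F\otimes\bU_G$ through its antipode. Filtering by the degree in $\bU_G$,
we obtain a filtered $D$-module with
$$\gr\cM(F)=(F\otimes\C[\p])^{K'},$$
on which $R$ acts through the isomorphism of Lemma \ref{inv}. This module
of covariants is finitely generated and torsion-free over $R$. So $\cM(F)$
has the same properties over $D$.

Let $m_0,\dots,m_d$ be covariants, where $d=\dim F$. Choose a
$K'$-invariant inner product on $F$. On the real form of $\p$, the Gram
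matrix $(\langle m_i,m_j\rangle)$ is singular, and its entries are
invariant polynomials. Thus there are $c_i\in R$, not all zero, such that
$\sum c_im_i$ is pointwise orthogonal to each $m_j$. Then $\sum c_im_i=0$.
This shows that $\gr\cM(F)$ has rank at most $d$, so
$$\limsup_{k\to\infty}\ \dim\cM(F)_{\le k}\big/\dim D_{\le k}\le d.$$
On the other hand, $r$ independent elements of degree at most $k_0$ give
$\dim\cM(F)_{\le k}\ge r\dim D_{\le k-k_0}$. Hence $r\le d$.
\end{proof}

We now construct $\dim F$ continuous families of invariant functionals.
This is the usual integration over the open orbit; compare \cite{Fr}.

\begin{prop}\label{period}
There is a meromorphic family of continuous linear maps
$$\ell_\lambda\colon F\otimes C^\infty(M\backslash\bK)\to F
\qquad(\lambda\in\fa^*)$$
which are invariant under the action of $H$ on $F\otimes I(\lambda)$ and
are surjective for $\lambda$ in a nonempty open set.
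\end{prop}

\begin{proof}
Consider first the complexified groups. The classical branching laws are
multiplicity-free, so $\bP$ has an open orbit on the affine variety
$\bG/H$ \cite{VK}. Let $\Omega=\bP\gamma H$ be its preimage in $\bG$, with
$\gamma$ real. The stabilizer $\bP\cap\gamma H\gamma^{-1}$ is finite
because $\dim\bP+\dim H=\dim\bG$. It is killed by every character of $\bP$
occurring in $\C[\bG/H]$. These characters correspond to the interlacing
pairs of highest weights, and they generate the character group of $\bP$.
So the stabilizer is unipotent, hence trivial. Therefore every
$g\in\Omega$ factors uniquely as $g=p(g)\gamma h(g)$, and the maps $p$ and
$h$ are regular and defined over $\R$. For real $g$, let $a(g)\in A$ be
the $A$-component of $p(g)$.

The ideal of the complement of the open orbit contains a $\bP$-eigenvector.
Multiplying it by its complex conjugate and normalizing, we get a regular
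function $u_0$ on $\bG$ whose zero set is $\bG\setminus\Omega$, with
$u_0=a^{\mu_0}$ at the real points of $\Omega$ for some $\mu_0\in\fa^*$.
The function $a^\mu$ is regular and invertible on $\Omega$ for all $\mu$
in a lattice spanning $\fa^*$. Add a large multiple of $\mu_0$ to each
vector of a basis of this lattice. We obtain a basis $(\mu_j)$ of $\fa^*$
such that each $u_j=a^{\mu_j}$ is regular on $\bG$ with zero set
$\bG\setminus\Omega$.

Define
$$\ell_\lambda(v\otimes f)=\int_H f(\gamma h)\,hv\,dh
=\int_{\bK}f(k)\,a(k)^{\rho-\lambda}\,h(k)v\,dk,$$
with suitably normalized Haar measures. The two expressions integrate the
same density over $\bP\backslash\bG$. Write $\rho-\lambda=\sum s_j\mu_j$,
so that $a^{\rho-\lambda}=\prod u_j^{s_j}$. The function $h(k)v$ becomes
regular after multiplication by a power of $\prod u_j$. Hence the integral
converges when all $\operatorname{Re}s_j$ are large. By \cite{At,BG}, a
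product of complex powers of nonnegative analytic functions on a compact
manifold continues meromorphically as a distribution. This gives the
continuation of $\ell_\lambda$.

The first expression shows that $\ell_\lambda$ is invariant. Taking $f$
concentrated near $\bP\gamma$ shows that it is surjective in the range of
convergence.
\end{proof}

\begin{theorem}\label{base}
For the pairs \eqref{eq:pairs}, every Harish-Chandra module of $G$ has
{\rm (AC)} for $G'$.
\end{theorem}

\begin{proof}
A finite functional on $\pi$ generates a Harish-Chandra module $\Xi$ of
$G'$, and evaluation is an invariant functional on $\pi\otimes\Xi$. So it
suffices to prove that an $(\h,K')$-invariant functional $\xi$ on a
Harish-Chandra module $\Pi$ of $\bG$ is continuous.

Let $\lambda_0\in\fa^*$ have dominant real part. Let $\cO$ be the ring of
germs of holomorphic functions at $\lambda_0$, with maximal ideal $\m$. It
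is a Noetherian local domain, flat over $D$. The Lie algebra acts on $C_0$
polynomially in $\lambda$, so it acts on $\cI:=C_0\otimes\cO$. Acting on
the vector $1$ gives a map
\begin{equation}\label{eq:family}
\bU\otimes_D\cO\longrightarrow\cI.
\end{equation}
On each $\bK$-isotypic component, this is a map of free $\cO$-modules of
the same finite rank, and it is surjective modulo $\m$, by Theorem
\ref{sph}. So \eqref{eq:family} is an isomorphism. The module
$$\Pi_k:=F\otimes\cI/\m^k\cI$$
is a Harish-Chandra module with globalization
$F\otimes C^\infty(M\backslash\bK)\otimes\cO/\m^k$.

We claim that $\Pi$ is a quotient of a finite direct sum of such modules,
for varying $\lambda_0$. Presentations of this kind are used in \cite{BK}.
Every $\bK$-type occurs in an algebraic representation of $\bG$. By the
tensor identity, there is thus a surjection $F\otimes\bU\to\Pi$ for some
$F$. It corresponds to a vector in the finite-dimensional $D$-module
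$(F^*\otimes\Pi)^{\bK}$, so it factors through $F\otimes\bU/J\bU$ for a
cofinite ideal $J\subset D$. Splitting $D/J$ into its local factors, we
may assume that it is local. Choose $\lambda_0$ with dominant real part
above its maximal ideal. Then $\cO/J\cO$ is a nonzero free $D/J$-module of
finite rank. Hence the $D$-module $D/J$ is a quotient of some $\cO/\m^k$,
and the claim follows from \eqref{eq:family}.

By Lemma \ref{descend}, we may now assume that $\Pi=\Pi_k$, and it is
enough to show that the pullback of $\xi$ to $\Pi_{k'}$ is continuous for
some $k'\ge k$. Put
$$\cM_\cO:=\cM(F)\otimes_D\cO=(F\otimes\cI)_{\h,K'}.$$
Then $\xi$ is a linear functional on $\cM_\cO/\m^k\cM_\cO$. Choose a
nonzero $b\in\cO$ such that $b(\lambda)\ell_\lambda$ is holomorphic at
$\lambda_0$. It induces an $\cO$-linear map
$$\ell\colon\cM_\cO\longrightarrow F\otimes\cO.$$

By Proposition \ref{period} and the density of $C_0$, there are $\dim F$
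vectors in $F\otimes C_0$ whose images under $\ell_\lambda$ are independent
for some $\lambda$. Their determinant is a nonzero meromorphic function on
$\fa^*$, so the image of $\ell$ has rank $\dim F$. By Proposition
\ref{rank}, $\cM(F)$ embeds in $D^{\dim F}$. By flatness, $\cM_\cO$ is
torsion-free of rank at most $\dim F$. It follows that $\ell$ is injective.

The Artin--Rees lemma now gives $k'\ge k$ such that
$$\ell^{-1}(F\otimes\m^{k'})\subset\m^k\cM_\cO .$$
Therefore $\xi=\zeta\circ\ell$ for some linear functional $\zeta$ on the
finite-dimensional space $F\otimes\cO/\m^{k'}$. The map
$\Pi_{k'}\to F\otimes\cO/\m^{k'}$ induced by $\ell$ is given by finitely
many Taylor coefficients of $b(\lambda)\ell_\lambda$, so it is continuous.
Hence $\xi$ is continuous on $\Pi_{k'}$.
\end{proof}

\section{Oscillator modules}

Let $(W,\langle\,,\rangle)$ be a real symplectic space and $(G_1,G_2)$ an
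irreducible reductive dual pair in $\Sp(W)$. Thus $G_1$ and $G_2$ are the
isometry groups of two forms (type I) or two general linear groups (type
II). We include the small cases, such as $(\Sp_{2n}(\C),\OO_1(\C))$, in
which they are not mutual centralizers. We use the same letters for
subgroups of $\Sp(W)$ and for their preimages in the metaplectic group.

Call a Lagrangian subspace of $W_\C$ {\it positive} or {\it negative} if
the Hermitian form $h(u,v)=i\langle u,\bar v\rangle$ is positive or
negative definite on it. Fix a positive Lagrangian $z_0$ stable under
$K_1K_2$. Let $\omega$ be the Fock module whose vacuum vector is killed by
$z_0$. It is dense in the smooth oscillator representation
$\omega^\infty$. For a finite set $\Sigma$ of $K_2$-types, let
$\omega(\Sigma)$ be the sum of the corresponding isotypic components.

Let $G^\sharp\supset G_1$ be the centralizer of $K_2$. Let $K^\sharp$ and
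$Q$ be the stabilizers of $z_0$ in $G^\sharp$ and in
$G^\sharp_\C\subset\Sp(W_\C)$. The orbit $\cD=G^\sharp z_0$ is a Hermitian
symmetric domain, open in $G^\sharp_\C/Q$.

\begin{theorem}[\cite{H1,H2}]\label{howe}\hfill
\begin{enumerate}
\item The module $\omega(\Sigma)$ is a finite direct sum of irreducible
$(\g^\sharp,K^\sharp)$-modules $L$. Each $L$ is generated by a
finite-dimensional $(\q,K^\sharp)$-submodule $L_0$. This is an algebraic
representation of the double cover $\widetilde Q$ of $Q$ defined by the
square root of the determinant on $z_0$.
\item Either $G^\sharp=G_1$, or $(G_1,G^\sharp)$ is one of the following
standard inclusions.
$$\begin{array}{c|c||c|c}
G_1&G^\sharp&G_1&G^\sharp\\ \hline
\GL_n(\R)&\Sp_{2n}(\R)&\OO_n(\C)&\OO^*(2n)\\
\GL_n(\C)&\UU(n,n)&\Sp_{2n}(\C)&\Sp_{4n}(\R)\\
\GL_n(\mathbb H)&\OO^*(4n)&\Sp_{2n}(\R)&G_1\times G_1\\
\OO(p,q)&\UU(p,q)&\UU(p,q)&G_1\times G_1\\
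\Sp(p,q)&\UU(2p,2q)&\OO^*(2n)&G_1\times G_1
\end{array}$$
In the last three cases the two factors of $\cD$ have opposite complex
structures. In all ten cases $\dim_\C\cD=\dim_\R G_1/K_1$.
\item The images of $Z(\g_1)$ and $Z(\g_2)$ in $\operatorname{End}(\omega)$
are finite over a common subalgebra $\cZ$, which commutes with both groups
{\rm(}see also \cite{Prz}{\rm)}.
\end{enumerate}
\end{theorem}

Fix an Iwasawa decomposition $G_1=A_1N_1K_1$, and put $\s=\fa_1\oplus\n_1$.
Let $B\subset\Sp(W_\C)$ be the connected algebraic group with Lie algebra
$\s$. The next lemma is a case of the complex Iwasawa decomposition on the
crown domain \cite{KS,GM}. We include a direct proof.

\begin{lemma}\label{crown}
Suppose that $G^\sharp\ne G_1$. For each $z\in\cD$, the infinitesimal
action $\s\to T_z\cD$ is bijective. In particular, $\g^\sharp=\s\oplus\q$.
\end{lemma}

\begin{proof}
The dimensions agree, so we prove injectivity. The assertion depends only
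on the inclusion $G_1\subset G^\sharp$ and on the complex structure of
$\cD$ up to conjugation. By Theorem \ref{howe}(2), in type I we may
therefore assume that the form defining $G_2$ is hyperbolic. In both
types, $W$ is then the direct sum of two $G_1$-stable real Lagrangians.
Let $c$ act by $1$ on one of them and by $-1$ on the other. It commutes
with $G_1$ and changes the sign of the symplectic form.

Suppose that $Y\in\s$ preserves $z$. It also preserves the negative
Lagrangian $cz$, and $W_\C=z\oplus cz$. Let $j$ act by $i$ on $z$ and by
$-i$ on $cz$. The bilinear form $b(x,y)=\langle jx,y\rangle$ is symmetric,
and $Y$ is skew for $b$. Write a nonzero real vector as $w=u+u'$, with
$u\in z$ and $u'\in cz$. Then $b(w,w)=h(u-u',u+u')$, so
$$\operatorname{Re}b(w,w)=h(u,u)-h(u',u')>0.$$
Hence $b$ is nondegenerate on the complexification of every real subspace.

The split solvable group $A_1N_1$ preserves a complete flag in $W$. By the
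Gram--Schmidt process, there is a $b$-orthonormal basis adapted to this
flag. In that basis $Y$ is triangular and skew-symmetric, so $Y=0$.
\end{proof}

It follows that $L=U(\s)L_0$ if $G^\sharp\neq G_1$. Thus in all cases
\begin{equation}\label{eq:fg}
\omega(\Sigma)\ \text{is finitely generated over}\ U(\g_1).
\end{equation}
By Theorem \ref{CW}(2), $\omega^\infty$ and $L^\infty$ induce the same
topology on $L$.

\begin{prop}\label{solv}
Suppose that $G^\sharp\ne G_1$. Let $E$ be a finite-dimensional
$\s$-module on which $\n_1$ acts nilpotently. Then every $\s$-map
$\eta\colon L\to E$ is continuous.
\end{prop}

\begin{proof}
By Lemma \ref{crown}, every point of $\cD$ has an open $B$-orbit in the
irreducible variety $G^\sharp_\C/Q$. Hence $\cD\subset Bz_0$, and
$B\to Bz_0$ is a finite covering. Since $\cD$ is simply connected, this
covering has a holomorphic section over $\cD$ sending $z_0$ to $1$. The
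section is semialgebraic, because its graph is a connected component of a
semialgebraic set. We obtain a factorization
$$g=s(g)q(g),\qquad s(g)\in B,\quad q(g)\in Q,$$
of the image of each $g\in G^\sharp$ in $\Sp(W)$. Both factors are
continuous semialgebraic functions of that image.

We lift $s$ to the universal cover of $B$, which acts on $E$, with $s=1$
on $K^\sharp$. Since $G^\sharp$ retracts to $K^\sharp$, the map $q$ has a
lift to $\widetilde Q$ extending the inclusion of $K^\sharp$. For
$v\in L_0$, define an analytic function on $G^\sharp$ by
$$\Phi_v(g)=s(g)\,\eta\big(q(g)v\big).$$
It is $\s$-equivariant on the left, and $v\mapsto\Phi_v$ is a
$(\q,K^\sharp)$-map for the right regular action. So it extends to a
$(\g^\sharp,K^\sharp)$-map $v\mapsto\Phi_v$ on
$\widetilde L=U(\g^\sharp)\otimes_{U(\q)}L_0$.

The map $v\mapsto\Phi_v(1)$ is $\s$-equivariant and agrees with $\eta$ on
$L_0$. As $\widetilde L=U(\s)L_0$, it is the pullback of $\eta$. If $v$
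lies in the kernel of $\widetilde L\to L$, then all derivatives of
$\Phi_v$ vanish on $K^\sharp$, so $\Phi_v=0$. Hence $\Phi_v$ is defined
for $v\in L$, and $\Phi_v(1)=\eta(v)$.

We next bound $\Phi_v$ for $v\in L_0$. Write $s(g)=\exp(t(g))\,n(g)$, with
$t(g)\in\fa_1$ and $n(g)$ unipotent. A continuous semialgebraic function
on a closed semialgebraic set has polynomial growth. Thus the actions of
$n(g)$ on $E$ and of $q(g)$ on $L_0$ are bounded by powers of $\|g\|$.
For an algebraic character $\chi$ of $B$, the same applies to
$\phi(g)=e^{\chi(t(g))}$ and to its inverse. So
$\operatorname{Re}\chi(t(g))=O(1+\log\|g\|)$.

The function $\operatorname{Im}\chi(t(g))$ is a continuous argument of
$\phi$. The sets $\{\phi\notin\R_{<0}\}$ and $\{\phi\notin\R_{>0}\}$ cover
$G^\sharp$ and have finitely many connected components. On each component
the argument varies by at most $2\pi$, so it is bounded. Consequently
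$\|t(g)\|=O(1+\log\|g\|)$, and $\Phi_v(g)=O(\|g\|^r)$ for some $r$.

The functions $\Phi_v$ are right $K^\sharp$-finite and
$Z(\g^\sharp)$-finite, so they lie in $\cA_r(G^\sharp)\otimes E$. By
Theorem \ref{CW}(2), the map $L\to\cA_r(G^\sharp)\otimes E$ is continuous.
Evaluating at $1$ shows that $\eta$ is continuous.
\end{proof}

\begin{theorem}\label{osc}
For every finite set $\Sigma$ of $K_2$-types, $\omega(\Sigma)$ has
{\rm (AC)} for $G_1$. In particular, $\omega$ has {\rm (AC)} for
$G_1\times G_2$.
\end{theorem}

\begin{proof}
It is enough to treat one summand $L$. If $G^\sharp=G_1$, then $L$ is a
Harish-Chandra module of $G_1$, and there is nothing to prove.

Otherwise, write a finite functional as $\xi\circ T$, where
$T\colon L\to\tau$ is a map to a Harish-Chandra module of $G_1$ and
$\xi\in\tau^\vee$. We have $\xi=\xi\circ\mathrm{pr}$, where $\mathrm{pr}$
is the projection onto finitely many $K_1$-isotypic components. By
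Casselman's theorem (\cite{C1}, \cite[Chapter 4]{Wa}), the spaces
$\tau/\n_1^k\tau$ are finite-dimensional and $\bigcap_k\n_1^k\tau=0$. For
large $k$, the quotient map $\kappa\colon\tau\to\tau/\n_1^k\tau$ is thus
injective on $\mathrm{pr}(\tau)$. Hence
$$\xi\circ T=\zeta\circ(\kappa T)\circ\mathrm{pr}$$
for some functional $\zeta$ on $\tau/\n_1^k\tau$. The projection
$\mathrm{pr}$ is continuous on $L$, and $\kappa T$ is continuous by
Proposition \ref{solv}.

The last assertion follows because the projection
$\omega\to\omega(\Sigma)$ is continuous.
\end{proof}

\section{Tensor products with oscillator modules}

Let $V$ and $X$ be nonzero spaces of one of the following kinds:
\begin{itemize}
\item[(i)] a quadratic space and a symplectic space, over $\R$ or $\C$;
\item[(ii)] a Hermitian space and a skew-Hermitian space over $\C$;
\item[(iii)] two vector spaces without forms, over $\R$ or $\C$.
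\end{itemize}
Their automorphism groups $G(V)$ and $G(X)$ form a dual pair. The real
symplectic space is $V\otimes X$ in cases (i) and (ii), and the sum of
$V\otimes X$ and its dual in case (iii). Let $\omega_V$ be the Fock module.
We call a space {\it split} if its form is hyperbolic or, in case (iii),
if its dimension is even.

Fix a decomposition $V=V'\oplus\LL$, orthogonal in cases (i) and (ii),
with $V'\ne0$ and $\dim\LL=1$. Let $\widetilde G(X)$ be the metaplectic
double cover of $G(X)$ acting on $\omega_\LL$. The cover is the same for
all lines $\LL$. Writing $V$ as a sum of lines, we obtain an action of
$\widetilde G(X)$ on $\omega_V$. The metaplectic cover of $G(V)$ has a
genuine character, and after twisting by it we let $G(V)$ itself act. With
compatible choices,
\begin{equation}\label{eq:seesaw}
\omega_V=\omega_{V'}\otimes\omega_\LL,\qquad
\omega_V^\infty=\omega_{V'}^\infty\hot\omega_\LL^\infty
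\end{equation}
for the group $G(V')\times\widetilde G(X)$, where $G(V')$ acts trivially
on $\omega_\LL$. This is Kudla's seesaw \cite{Ku}, the standard link
between the two kinds of periods in \cite{GGP}. The changes of covers and
characters do not affect \eqref{eq:fg}, Theorem \ref{howe}(3) or Theorem
\ref{osc}.

\begin{example}\label{ladder}
Let $G(X)=\UU(n-1,1)$. For one sign of $\LL$, and up to a character,
$\omega_\LL$ is $\C[z_1,\dots,z_n]$ with the action
$$E_{ij}=-z_j\partial_i,\quad E_{in}=-\partial_i\partial_n,\quad
E_{ni}=z_iz_n,\quad E_{nn}=z_n\partial_n+1\qquad(i,j<n).$$
The summand generated by $1$ has the basis $\prod_{i<n}(z_iz_n)^{b_i}$. It
is the $\mathfrak{gl}_n$-module $L(e_n)$ of \cite{GJKK}.
\end{example}

The following proposition lets us move property (AC) between a
Harish-Chandra module and an oscillator module.

\begin{prop}\label{transfer}
Let $(G_1,G_2)$ and $\omega$ be as in Section 3. Let $C$ be a reductive
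subgroup of $G_1$, and let $E$ be a dense $(\mathfrak c,K_C)$-submodule of
an SF-representation of $C$.
\begin{enumerate}
\item Suppose that $\pi\otimes E$ has {\rm (AC)} for $C$ for every
Harish-Chandra module $\pi$ of $G_1$. Then $\omega\otimes E$ has
{\rm (AC)} for $C\times G_2$.
\item Suppose that $\omega\otimes E$ has {\rm (AC)} for $C\times G_2$. Let
$\pi$ be a Harish-Chandra module of $G_1$ which is spanned by the images
of $(\g_1,K_1)$-maps $\omega\to\pi$. Then $\pi\otimes E$ has {\rm (AC)}
for $C$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\xi$ be finite for $C\times G_2$. There are a finite set $\Sigma$
and a cofinite ideal $J\subset\cZ$ such that $\xi$ factors through a
functional $\xi'$ on $\pi\otimes E$, where
$$\pi=\omega(\Sigma)/J\omega(\Sigma).$$
By \eqref{eq:fg} and Theorem \ref{howe}(3), $\pi$ is a Harish-Chandra
module of $G_1$. The map $\omega\to\pi$ is continuous by Theorem \ref{osc}
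and Lemma \ref{extend}. The functional $\xi'$ is finite for $C$, so it is
continuous. Hence $\xi$ is continuous.

(2) Since $\pi$ has finite length, there is a surjection
$(T_1,\dots,T_k)\colon\omega(\Sigma)^k\to\pi$ for some $\Sigma$ and $k$.
By Theorem \ref{osc} and Lemma \ref{extend}, it extends continuously to
the completions. Extend each $T_j$ by zero on the other $K_2$-types. It
kills $J\omega$ for a cofinite ideal $J\subset Z(\g_1)$. By Theorem
\ref{howe}(3), the same is true for a cofinite ideal of $Z(\g_2)$.

Now let $\xi$ be a functional on $\pi\otimes E$ which is finite for $C$.
Then each $\xi\circ(T_j\otimes1)$ is finite for $C\times G_2$, so it is
continuous. By Lemma \ref{descend}(2), $\xi$ is continuous.
\end{proof}

The spanning condition in (2) holds in the stable range, by the usual
argument.

\begin{lemma}\label{stable}
Let $G_1$ and $G_2$ be attached to spaces $V_1$ and $V_2$ of one of the
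kinds {\rm (i)--(iii)}, taken in either order. Suppose that $V_2$ is split
of dimension $2N$, with $N\ge\dim V_1$. There is a character $\nu$ of $G_1$
such that, for every Harish-Chandra module $\pi$ of the linear group
$G(V_1)$, the module $\nu\otimes\pi$ is spanned by images of $\omega$.
\end{lemma}

\begin{proof}
The group $G_1$ preserves a polarization. In the corresponding
Schr\"odinger model, $\omega^\infty$ is the Schwartz space of $Y$, where
$Y=V_1^N$ in cases (i) and (ii), and $Y=V_1^N\oplus(V_1^*)^N$ in case
(iii). The action is the linear one twisted by a character $\nu$.

Let $y\in Y$ consist of a basis of $V_1$, together with the dual basis in
case (iii), and zeros. The map $g\mapsto gy$ is a closed embedding of
$G(V_1)$, and $\|g\|$ is bounded by a polynomial in $\|gy\|$. For
$v\in\pi$, the formula
$$\phi\longmapsto\int_{G(V_1)}\phi(gy)\,gv\,dg$$
therefore defines a continuous $G_1$-map
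$\omega^\infty\to\nu\otimes\pi^\infty$. Using an approximate identity, we
see that $v$ lies in the closure of the image of $\omega$. Since $\pi$ is
admissible, $v$ lies in that image.
\end{proof}

\begin{theorem}\label{main}\hfill
\begin{enumerate}
\item Let $G=\widetilde G(X)$, the metaplectic cover of $\Sp_{2n}(\R)$,
$\Sp_{2n}(\C)$, $\UU(p,q)$, $\GL_n(\R)$ or $\GL_n(\C)$. For all
Harish-Chandra modules $\pi$ and $\tau$ of $G$, we have
$$\Hom_{\g,K}(\pi\otimes\omega_\LL,\tau)=
\Hom_G(\pi^\infty\hot\omega_\LL^\infty,\tau^\infty).$$
\item Let $(G,G')$ be one of the pairs
\begin{gather*}
(\GL_{n+1}(\R),\GL_n(\R)),\qquad(\GL_{n+1}(\C),\GL_n(\C)),\\
(\UU(p+1,q),\UU(p,q)),\\
(\OO(p+1,q),\OO(p,q)),\qquad(\OO_{n+1}(\C),\OO_n(\C)),
\end{gather*}
or one of the corresponding pairs of special orthogonal groups. For all
Harish-Chandra modules $\pi$ of $G$ and $\tau$ of $G'$, we have
$$\Hom_{\g',K'}(\pi,\tau)=\Hom_{G'}(\pi^\infty,\tau^\infty).$$
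\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{extend}, we must prove (AC) for $\pi\otimes\omega_\LL$ in
(1) and for $\pi$ in (2). We apply Proposition \ref{transfer} to two sets
of data:
$$\begin{array}{lllll}
\text{(a)}&G_1=G(V),&G_2=\widetilde G(X),&C=G(V'),&E=\C;\\
\text{(b)}&G_1=\widetilde G(X),&G_2=G(V'),&C=\widetilde G(X),&E=\omega_\LL.
\end{array}$$
By \eqref{eq:seesaw}, the condition on $\omega\otimes E$ is the same for
both, namely
\begin{equation}\label{eq:star}
\omega_V\ \text{has (AC) for}\ G(V')\times\widetilde G(X).
\end{equation}

(1) Given $X$ and $\LL$, choose $V'$ split with $\dim V'\ge2\dim X$. Up to
finite index, $(G(V),G(V'))$ is one of the pairs \eqref{eq:pairs}. Theorem
\ref{base} and Proposition \ref{transfer}(1) for (a) give \eqref{eq:star}.

Let $\epsilon$ be the nontrivial element of the kernel of
$\widetilde G(X)\to G(X)$. By Proposition \ref{transfer}(2) for (b) and
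Lemma \ref{stable}, the module $\pi\otimes\omega_\LL$ has (AC) whenever
$\epsilon$ acts on $\pi$ by $\nu(\epsilon)$.

It remains to treat $\pi$ on which $\epsilon$ acts by $-\nu(\epsilon)$. Let
$\xi$ be a finite functional on $\pi\otimes\omega_\LL$, and let $\Xi$ be
the Harish-Chandra module that it generates. Since $\epsilon$ acts by $-1$
on $\omega_\LL$, it acts by $\nu(\epsilon)$ on $\Xi$. Evaluation defines a
$(\g,K)$-map $\Xi\otimes\omega_\LL\to\pi^\vee$. It is continuous by the
case already proved and Lemma \ref{extend}. By Theorem \ref{CW}(1), the
evaluation form on $\Xi\times\omega_\LL\times\pi$ is continuous, and so is
$\xi$.

(2) Write $(G,G')=(G(V),G(V'))$. If $V'=0$, then $\pi$ is
finite-dimensional, and there is nothing to prove. Otherwise, choose $X$
split with $\dim X\ge2\dim V$. Part (1) and Proposition \ref{transfer}(1)
for (b) give \eqref{eq:star}. By Proposition \ref{transfer}(2) for (a) and
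Lemma \ref{stable}, every Harish-Chandra module of $G(V)$ has (AC) for
$G(V')$.

Finally, a Harish-Chandra module of $\SO(V)$ is a direct summand of the
restriction of a Harish-Chandra module of $\OO(V)$. This settles the
special orthogonal groups.
\end{proof}

\section{Multiplicities, theta lifts and translation functors}

By Theorem \ref{main}, any computation of one of the smooth multiplicities
is also a computation of the algebraic one. In particular, the smooth
spaces have dimension at most one for irreducible representations
\cite{SZ,LS}, and we obtain the following.

\begin{corollary}\label{one}
Let $\pi$ and $\tau$ be irreducible Harish-Chandra modules.
\begin{enumerate}
\item In the setting of Theorem {\rm\ref{main}(1)},
$\dim\Hom_{\g,K}(\pi\otimes\omega_\LL,\tau)\le1$.
\item In the setting of Theorem {\rm\ref{main}(2)},
$\dim\Hom_{\g',K'}(\pi,\tau)\le1$.
\end{enumerate}
\end{corollary}

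Next let $(G_1,G_2)$ be any irreducible dual pair, and let $\pi$ be an
irreducible Harish-Chandra module of $G_1$. Let $N_\pi$ be the common
kernel of all $(\g_1,K_1)$-maps $\omega\to\pi$, and let $N_\pi^\infty$ be
the common kernel of all continuous $G_1$-maps $\omega^\infty\to\pi^\infty$.
By \cite{H2}, we have $\omega/N_\pi\cong\pi\otimes\Theta(\pi)$ for a
Harish-Chandra module $\Theta(\pi)$ of $G_2$. This is the algebraic full
theta lift. The smooth one is defined in the same way from
$\omega^\infty/N_\pi^\infty$.

\begin{theorem}
The smooth full theta lift is the globalization of the algebraic one; that
is,
$$\omega^\infty/N_\pi^\infty\cong\pi^\infty\hot\Theta(\pi)^\infty .$$
\end{theorem}

\begin{proof}
By Theorem \ref{osc} and Lemma \ref{extend}, the algebraic quotient map
extends to a continuous map
$T\colon\omega^\infty\to\pi^\infty\hot\Theta(\pi)^\infty$. By Lemma
\ref{descend}(1), $T$ is surjective and open, and its kernel is the closure
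of $N_\pi$. A continuous $G_1$-map $\omega^\infty\to\pi^\infty$ sends
$\omega$ into $\pi$, so it kills $N_\pi$. Hence $\ker T\subset N_\pi^\infty$.
Composing $T$ with the continuous functionals on $\Theta(\pi)^\infty$ gives
the opposite inclusion.
\end{proof}

We end with translation functors. Let
$G=\widetilde G(X)$, and let $J\subset Z(\g)$ be a cofinite ideal. Define
$$\mathcal T_J(\pi):=(\pi\otimes\omega_\LL)\big/J(\pi\otimes\omega_\LL).$$
By Example \ref{ladder}, this is the analogue for Harish-Chandra modules of
the functor $\overline{\mathcal E}$ of \cite{GJKK}.

\begin{prop}
Let $\pi$ be a Harish-Chandra module of $G$, and put
$S=\pi^\infty\hot\omega_\LL^\infty$.
\begin{enumerate}
\item $\mathcal T_J(\pi)$ is a Harish-Chandra module. If $\pi$ is
irreducible, the head of $\mathcal T_J(\pi)$ is multiplicity-free.
\item $\mathcal T_J(\pi)^\infty\cong S/\overline{JS}$.
\end{enumerate}
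\end{prop}

\begin{proof}
(1) For a $K$-type $\delta$, put $P=U(\g)\otimes_{U(\kk)}\delta^*$. Then
$P/JP$ is a Harish-Chandra module for every cofinite $J$. Let $\check J$ be
the image of $J$ under the antipode. Frobenius reciprocity gives
$$\Hom_K(\mathcal T_J(\pi),\delta)\cong
\Hom_{\g,K}\big(\pi\otimes\omega_\LL,(P/\check JP)^\vee\big).$$
The right side is finite-dimensional, by Corollary \ref{one}(1) and
induction on the lengths of the two modules. So $\mathcal T_J(\pi)$ is
admissible. It is killed by $J$, so it has finite length. The assertion on
the head is Corollary \ref{one}(1).

(2) The map $\mathcal T_J(\pi)\to S/\overline{JS}$ has dense image. It is
injective, because by Theorem \ref{main}(1) the quotient map extends to a
continuous map $S\to\mathcal T_J(\pi)^\infty$, which kills $\overline{JS}$.
Now apply Theorem \ref{CW}(2).
\end{proof}

\end{document}
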